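# Finite difference schemes of arbitrary order for the invariant measure of the stochastic Allen–Cahn equation in dimensions $d\le 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Measuring the discretisation error of the stochastic Allen–Cahn equation in a weaker Besov norm improves the rate, but for the standard scheme the gain is known to stop at rate $1$. We show that there is no such limit for the invariant measure, the $\Phi^4_d$ measure on the torus, for $d\le3$ and all values of the parameters. For any $\delta,R>0$ we construct a finite difference scheme with a fixed stencil and mesh $1/n$ whose invariant measure reproduces the joint law of all Fourier modes up to frequency $n^{1-\delta}$ with total variation error $O(n^{-R})$. We also prove that the error of the standard scheme has a complete expansion in powers of $1/n$ and $\log n$. This gives a non-perturbative proof of Symanzik's expansion, and of Symanzik improvement to all orders, for $\Phi^4_2$ and $\Phi^4_3$ in finite volume.

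## 1 Introduction

Let $d\in\{1,2,3\}$, $\lambda>0$ and $a\in\mathbb R$. We study discretisations of the stochastic Allen–Cahn equation
$$\partial_tu=\Delta u-au-\lambda u^3+\sqrt2\,\xi \tag{1.1}$$
on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, where $\xi$ is a space-time white noise. For $d\ge2$ the equation has to be renormalised. Its invariant measure $\nu$ is the $\Phi^4_d$ measure, whose samples have regularity just below
$$\alpha:=1-d/2 .$$

For $d=1$, finite differences with mesh $1/n$ converge at strong rate $1/2$ [Gy99], and this is optimal pointwise [DG01]. Gerencsér and Singh [GS22] showed that regularity can be exchanged for rate: for $\theta\in(-1/2,0]$ the error in $B^\theta_{\infty,\infty}$ is of order $n^{\theta-\alpha+\varepsilon}$. They also showed that for their scheme the exchange stops at rate $1$, even against a single smooth test function. By sampling other functionals of the noise, temporal rate $1$ [DGK24] and spatial rate $3/2$ [AGK26] have since been reached.

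Less is known for singular equations. For $d=2$, Galerkin rates below $2/9$ are proved in [MZ21]. For $d=3$, lattice approximations converge by [HM18, ZZ18]. For the KPZ equation with mollified noise the sharp rate is $1/2$ [GHS26]. The rates available for invariant measures of white noise driven equations are also of low order, see e.g. [Br14, CGW20].

This leaves the question whether the roughness of the solution imposes a finite order on every local discretisation, however weak the norm. We show that for the invariant measure it does not. After adding finitely many local terms to the scheme, the bound $n^{\theta-\alpha+\varepsilon}$ holds for any prescribed $\theta<\alpha$, in all three dimensions.

In lattice field theory the question goes back to Symanzik [Sy83]; see [We10] for a review. He proposed that lattice expectations have asymptotic expansions in powers of the mesh and its logarithm, and that these terms can be removed by local corrections to the action. For four-dimensional theories with a momentum cutoff, improved actions were constructed order by order in perturbation theory by Wieczerkowski [Wi88] and Keller [Ke93]. We know of no earlier proof of either statement to all orders for the $\Phi^4_2$ or $\Phi^4_3$ measure itself. Theorems 1.3 and 1.4 give both.

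**Remark 1.1.** The results concern the invariant measure, not trajectories. The coupling in Theorem 1.3 is not obtained by driving both equations with the same noise, so the lower bounds of [DG01, GS22] do not apply to it. The use of other couplings to gain order is due, for SDEs, to Davie [Da14].

**Remark 1.2.** We integrate out the frequencies above a scale $L\ge n^\delta$ with a truncated perturbative solution of Polchinski's equation [Po84, KKS92, BBD24]. At such scales the truncation error is an arbitrarily high power of $1/n$, and large fields can be excluded on the whole torus at once. Two lattices can then be compared through explicit densities, with no analysis of the scales below $L$.

Several ingredients have precedents. Perturbation theory with controlled remainders for $\Phi^4_3$ goes back to [B+80]. Girsanov's theorem along the scales is used in [BG21], and truncated flows in [GM24]. The maximum principle for a coarse-grained field is used in [MW20, DGR23]. Choosing the improvement terms through the flow equation follows [Wi88, Ke93].

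### 1.1 The setup

Let $\Pi_n=(n^{-1}\mathbb Z/\mathbb Z)^d$ and $\langle f,g\rangle_n=n^{-d}\sum_{x\in\Pi_n}f(x)g(x)$. Gradients of functionals on $\mathbb R^{\Pi_n}$ refer to this inner product. The nearest neighbour Laplacian $\Delta_n$ has symbol $-n^2\omega^\circ(p/n)$, where $\omega^\circ(k)=\sum_{i=1}^d4\sin^2(k_i/2)$.

A *scheme* consists of the following data, none of which depends on $n$.

- An even real trigonometric polynomial $\omega$ with $\omega^\circ(k)\le\omega(k)\le|k|^2$ on $[-\pi,\pi]^d$. We write $A_n$ for the finite difference operator with symbol $\omega_n(p)=n^2\omega(p/n)$.
- An even integer $\mu\ge4$.
- A real polynomial $W$ in two scalar variables and finitely many variables $X_y$, $y\in\mathbb Z^d$. It is invariant under $(X_y)_y\mapsto(X_{-y})_y$, and the degree in $X$ of each monomial is even, positive and less than $\mu$.

The associated action is $S_n(\phi)=\frac12\langle\phi,A_n\phi\rangle_n+U_n(\phi)$, where
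$$U_n(\phi)=n^{-d}\sum_{x\in\Pi_n}\Big(\frac\lambda4\phi(x)^4+\mathbf 1_{\mu>4}\,n^{4-\mu}\phi(x)^\mu+n^3W\Big(\frac1n,\log n,\Big(\frac{\phi(x+y/n)}n\Big)_y\Big)\Big). \tag{1.2}$$
The spatial discretisation of (1.1) is $\partial_tu=-\nabla S_n(u)+\sqrt2\,\xi^n$, with $\xi^n$ the cell averages of $\xi$. Its invariant probability measure is
$$\nu_n(d\phi)\propto e^{-S_n(\phi)}\,d\phi .$$

The *standard scheme* has $\omega=\omega^\circ$ and $\mu=4$, and the last term in (1.2) is $\frac12(a-c_n)\phi(x)^2$, where
$$c_n=0\quad(d=1),\qquad c_n=\frac{3\lambda}{2\pi}\log n\quad(d=2),\qquad c_n=3\lambda G(0)\,n-\frac{3\lambda^2}{8\pi^2}\log n\quad(d=3).$$
Here $G(x)=(2\pi)^{-3}\int_{[-\pi,\pi]^3}e^{ik\cdot x}\omega^\circ(k)^{-1}dk$. This is the usual lattice approximation of the $\Phi^4_d$ measure [GRS75, HM18, GH21]; other conventions for the finite part of $c_n$ shift $a$. We define $\nu$ as its limit. The existence of the limit is reproved in Section 3.3.

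### 1.2 Function spaces

Let $\Pi_n^*=2\pi\mathbb Z^d\cap(-\pi n,\pi n]^d$ and $\hat\phi(p)=n^{-d}\sum_x\phi(x)e^{-ip\cdot x}$. A function on $\Pi_n$ is extended to $\mathbb T^d$ by
$$\iota\phi(x)=\sum_{p\in\Pi_n^*}\hat\phi(p)e^{ip\cdot x}.$$
We write $\|\cdot\|_\infty$ for the maximum norm on $\Pi_n$. The classical bound for trigonometric interpolation reads, for $n\ge2$,
$$\|\iota\phi\|_{L^\infty(\mathbb T^d)}\le C(\log n)^d\|\phi\|_\infty. \tag{1.3}$$
By $P_L$ we denote the projection onto the frequencies $|p|\le L$. With $f^{[j]}$ the Littlewood–Paley blocks on $\mathbb T^d$, the norm of $B^\theta=B^\theta_{\infty,\infty}(\mathbb T^d)$ is $\sup_j2^{j\theta}\|f^{[j]}\|_{L^\infty}$.

Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, never depend on $n$ or on the scales $K,L$. We write $\lesssim_*$ if a power of $\log n$ is also allowed. In the proofs $n$ is always large.

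For random $X$ and deterministic $Y$, we write $X\prec Y$ if
$$\mathbb P(|X|>n^\kappa Y)\lesssim_{\kappa,R}n^{-R}\qquad\text{for all }\kappa,R>0,$$
uniformly in any other parameters. This relation absorbs powers of $\log n$. It is preserved by products, and by maxima over polynomially many variables.

### 1.3 Main results

**Theorem 1.3.** *Let $d\in\{1,2,3\}$, $\lambda>0$ and $a\in\mathbb R$.*

*(i) For all $\delta\in(0,1)$ and $R>0$ there is a scheme such that, for all $n$,*
$$\big\|(P_{n^{1-\delta}}\iota)_\#\nu_n-(P_{n^{1-\delta}})_\#\nu\big\|_{\rm TV}\le Cn^{-R}.$$

*(ii) For all $\theta<\alpha$ and $\varepsilon>0$ there are a scheme, random variables $\phi\sim\nu$ and $\phi^n\sim\nu_n$ on a common probability space, and an almost surely finite $\eta$ such that, for all $n$,*
$$\|\phi-\iota\phi^n\|_{B^\theta}\le\eta\,n^{\theta-\alpha+\varepsilon}.$$

For the uncorrected scheme, the error can be expanded to all orders.

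**Theorem 1.4.** *Let $\nu_n$ belong to the standard scheme. Let $\psi=(\psi_1,\dots,\psi_k)$ be smooth real functions on $\mathbb T^d$ and let $\Phi:\mathbb R^k\to\mathbb R$. Assume one of the following:*

*(a) $\Phi$ is $C^1$ with polynomially bounded gradient;*

*(b) $\Phi$ is measurable and polynomially bounded, and the $\psi_i$ are trigonometric polynomials.*

*Then there are polynomials $Q_1,Q_2,\dots$ such that, for every integer $R\ge1$ and every $\varepsilon>0$,*
$$\int\Phi(\langle\phi,\psi\rangle_n)\,\nu_n(d\phi)=\int\Phi(\langle\phi,\psi\rangle)\,\nu(d\phi)+\sum_{i=1}^{R-1}\frac{Q_i(\log n)}{n^i}+O(n^{-R+\varepsilon}).$$

In particular, Theorem 1.4 applies to all smeared correlation functions, and it justifies Richardson extrapolation to any order.

**Remark 1.5.** The exponent in Theorem 1.3(ii) is optimal among all approximations by trigonometric polynomials of degree $O(n)$. The same bound with $-\varepsilon$ in place of $\varepsilon$ would force $\phi\in B^{\alpha+\varepsilon}$. This has probability zero, because $\phi$ can be written as a Gaussian free field plus a more regular remainder (see e.g. [GH21] for $d=3$).

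**Remark 1.6.** No non-perturbative tuning is needed. The coefficients of the schemes are given by a finite recursion of convergent integrals, described in the proof of Proposition 2.4.

## 2 Various tools

### 2.1 Kernels and multipliers

Fix a smooth nonincreasing function $\sigma$ with $\sigma=1$ on $(-\infty,1]$ and $\sigma=0$ on $[2,\infty)$. Put $\chi=\sigma^2$ and $h=-2\chi'\ge0$, and define
$$\sigma_L=\sigma(A_n/L^2),\qquad\chi_L=\chi(A_n/L^2),\qquad\dot C_L=L^{-3}h(A_n/L^2).$$
We use the same letters for these operators and their symbols. Note that $\dot C_L=\partial_L\chi_L/\omega_n$ away from the zero mode, that $\chi_L\chi_K=\chi_L$ for $K\ge2L$, and that $\chi_L=1$ for $L\ge6n$. Set $s_0=48$ and $L_*=s_0n$.

We call $\phi$ *$L$-band-limited* if $\hat\phi$ is supported in $\{\omega_n\le2L^2\}$. In $[-\pi n,\pi n]^d$ this set lies in $\{|p|\le3L\}$. Moreover $\chi_L(p)=1$ for $|p|\le L$.

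**Lemma 2.1.** *Let $1\le L\le L_*$. Let $F$ be smooth and $2\pi n$-periodic on $(\mathbb R^d)^j$, with derivatives of order $k$ bounded by $C_kL^{-k}$. Suppose that in $[-\pi n,\pi n]^{dj}$ it is supported in $\{\max_i|p_i|\le4L\}$. Then*
$$\check F(x)=(2\pi)^{-dj}\int_{[-\pi n,\pi n]^{dj}}F(p)e^{ip\cdot x}dp,\qquad x\in(n^{-1}\mathbb Z^d)^j,$$
*satisfies $|\check F(x)|\lesssim_kL^{dj}(1+L|x|)^{-k}$ for every $k$, and*
$$\max_{x\in\Pi_n}\Big|\sum_{p\in(\Pi_n^*)^j}F(p)\prod_{i=1}^j\hat\phi_i(p_i)e^{ip_i\cdot x}\Big|\lesssim\prod_{i=1}^j\|\phi_i\|_\infty .$$
*Each bound uses finitely many $C_k$. The same holds on $\mathbb T^d$, that is, for $n=\infty$.*

*Proof.* The first bound follows by integration by parts. It implies $n^{-dj}\sum_y|\check F(y)|\lesssim1$. The sum in the second bound equals $n^{-dj}\sum_y\check F(y)\prod_i\phi_i(x-y_i)$. ∎

With $s=L/n$ and $q=p/L$ we have $\omega_n(p)/L^2=\omega(sq)/s^2$, which is smooth in $(s,q)$ up to $s=0$. Also $\omega-\omega^\circ=O(|k|^4)$. By Lemma 2.1, the operators
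$$\sigma_L,\quad\chi_L,\quad L^3\dot C_L,\quad L^2A_n^{-1}(\chi_L-\chi_{L/2}),\quad n^2L^{-4}(A_n+\Delta_n)\chi_L \tag{2.1}$$
are therefore bounded for $\|\cdot\|_\infty$, uniformly in $n$ and $L$.

### 2.2 The effective potential

For even $m\ge2$ let $E_m=\{q\in(\mathbb R^d)^m:\sum_iq_i=0\}$. A *kernel* is a smooth real function on $E_m$ which is even and symmetric under permutations. A $2\pi n$-periodic kernel $F$ defines the functional
$$[F](\phi)=\sum_{p_1,\dots,p_{m-1}\in\Pi_n^*}F(p)\,\hat\phi(p_1)\cdots\hat\phi(p_m),\qquad p_m=-p_1-\dots-p_{m-1}.$$
For integers $\ell\ge1$ and even $m\ge2$ put
$$D=D(\ell,m)=2-\ell-\tfrac12(d-2)(m-2),\qquad I=\{(\ell,m):D\le4-m\}.$$
The condition defining $I$ is equivalent to $m-2\le2\ell/(4-d)$.

Sorting the terms of (1.2) by their degree and their power of $n$ gives a finite sum
$$U_n=\sum_{(\ell,m)\in I}n^D\,[w^{\ell,m}(\cdot/n)]. \tag{2.2}$$
Each $w^{\ell,m}$ is a kernel which is a trigonometric polynomial, with coefficients polynomial in $z=\log n$. The first two terms of (1.2) have $D=4-m$, and the terms of $W$ have $D\le3-m$. Conversely, any finite family of such kernels with $D\le3-m$ and $m<\mu$ comes from some $W$.

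We treat $z$ as an independent variable and write $h_s(q)=h(\omega(sq)/s^2)$. For $s\in(0,s_0]$ and $(\ell,m)\in I$ define kernels by
$$f^{\ell,m}(s,q)=s^{-D}w^{\ell,m}(sq)+\int_{s/s_0}^1\tau^{-D}\,b^{\ell,m}(s/\tau,\tau q)\,\frac{d\tau}\tau, \tag{2.3}$$
$$\begin{aligned}b^{\ell,m}(s,q)={}&\binom{m+2}2\int_{[-\pi/s,\pi/s]^d}h_s(q')\,f^{\ell,m+2}(s,q,q',-q')\,\frac{dq'}{(2\pi)^d}\\&-\sum\frac{m_1m_2}2\operatorname{Sym}\Big(f^{\ell_1,m_1}(s,q_1,\dots,q_{m_1-1},-\bar q)\,h_s(\bar q)\,f^{\ell_2,m_2}(s,\bar q,q_{m_1},\dots,q_m)\Big).\end{aligned} \tag{2.4}$$
The sum runs over $\ell_1+\ell_2=\ell$ and $m_1+m_2=m+2$. Here $\bar q=q_1+\dots+q_{m_1-1}$, $\operatorname{Sym}$ averages over permutations, and $f^{\ell,m}=0$ outside $I$.

This is a recursion in increasing $\ell$ and, for fixed $\ell$, decreasing $m$. All inductions over $I$ use this order. The kernels are smooth in $(s,q)$, polynomial in $z$ and $2\pi/s$-periodic in $q$. Formula (2.3) is the unique solution of
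$$(D+s\partial_s-q\cdot\nabla_q)f=-b,\qquad f(s_0,q)=s_0^{-D}w(s_0q). \tag{2.5}$$

Let $M$ be at least as large as every $\ell$ occurring in (2.2). With $z=\log n$ and $1\le L\le L_*$, set
$$V_L^{\ell,m}=L^D\,[f^{\ell,m}(L/n,\cdot/L)],\qquad V_L=\sum_{(\ell,m)\in I,\ \ell\le M}V_L^{\ell,m}.$$
Then $V_{L_*}=U_n$. The defect of $V_L$ in Polchinski's equation is
$$\mathcal E_L=\partial_LV_L+\tfrac12\operatorname{Tr}(\dot C_L\nabla^2V_L)-\tfrac12\langle\nabla V_L,\dot C_L\nabla V_L\rangle_n. \tag{2.6}$$

We have $D(\ell,m+2)=D(\ell,m)+2-d$ and $D(\ell_1,m_1)+D(\ell_2,m_2)=D(\ell,m)+2$. Hence, up to a common factor $L^{D-1}$, the three terms of (2.6) produce the left side of the equation in (2.5) and the two terms of (2.4). The one difference is that the trace gives a sum over $\Pi_n^*$ in place of the integral. So $\mathcal E_L(\phi)-\mathcal E_L(0)$ consists only of these differences between sums and integrals, and of the quadratic terms with $\ell_1+\ell_2>M$.

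### 2.3 Expansion of the kernels and choice of the scheme

Write $t=z+\log s$, so that $t=\log L$ in applications. All functions in this subsection are polynomial in $z$. We say that a function of $(s,z,q)$ is $O_*(s^R)$ if it and each of its $q$-derivatives is bounded by $Cs^R(1+|z|+|\log s|)^C$, locally uniformly in $q$. By $T_Jw$ we denote the Taylor polynomial of $w$ at $0$ of degree less than $J$, which is zero for $J\le0$.

For $e\in\mathbb Z$ we fix a linear operator $\mathcal S_e$ solving
$$(e+\partial_t-q\cdot\nabla_q)\,\mathcal S_eB=-B$$
among kernels that depend polynomially on $t$. Write $B=\sum_{0\le k\le e}B_k+\tilde B$, where $B_k$ is the homogeneous Taylor term of degree $k$ in $q$. Let $F_k$ be the polynomial solution of $(e-k+\partial_t)F_k=-B_k$, normalised by $F_k|_{t=0}=0$ if $k=e$. We set
$$\mathcal S_eB=\sum_{0\le k\le e}F_k+\int_0^1\tau^{-e}\tilde B(t-\log\tau,\tau q)\,\frac{d\tau}\tau .$$
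The integral converges together with all its $q$-derivatives.

**Lemma 2.2.** *Let $f$ solve (2.5). Suppose that $b=\sum_{0\le i<R}s^ib_i(t,z,q)+O_*(s^R)$, where the $b_i$ are kernels polynomial in $(t,z)$. Then*
$$f=\sum_{0\le i<R}s^i\,\mathcal S_{D+i}b_i+s^{-D}\,(T_{R+D}w+\kappa)(sq)+O_*(s^R).$$
*Here $\kappa$ is a polynomial kernel of degree less than $R+D$, with coefficients polynomial in $z$, which does not depend on $w$.*

*Proof.* The function $f-\sum_is^i\mathcal S_{D+i}b_i$ solves (2.5) with $b$ replaced by its remainder $\tilde b=O_*(s^R)$, and with $w$ replaced by a smooth $\tilde w$. The difference $\tilde w-w$ does not depend on $w$. We represent this solution by (2.3), and split $\tilde w$ and $\tilde b$ into their Taylor polynomials in $q$ of degree less than $J=R+D$ and the remainders.

After composition with $q\mapsto\tau q$, a remainder and all its $q$-derivatives gain a factor $\tau^J$. So the remainder of $\tilde w$ contributes $s^{-D}O_*(s^J)=O_*(s^R)$. The remainder of $\tilde b$ contributes $\int_{s/s_0}^1\tau^{J-D}(s/\tau)^R\,d\tau/\tau$ times logarithms, which is also $O_*(s^R)$.

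The Taylor term $\tilde b_k$ of degree $k<J$ contributes
$$s^{-D}\int_s^{s_0}v^{D-k}\,\tilde b_k(v,sq)\,\frac{dv}v .$$
Since $R+D-k>0$, the integral converges at $v=0$, and extending it to $(0,s_0]$ changes this expression by $O_*(s^R)$. The extended integrals, together with $T_J(\tilde w-w)$, form $\kappa$. ∎

We say that a scheme has *order* $r\in\mathbb N$ if $\omega(k)=|k|^2+O(|k|^{r+2})$ and, for all $(\ell,m)\in I$,
$$f^{\ell,m}=f_0^{\ell,m}(t,q)+O_*(s^r). \tag{2.7}$$
The *limit kernels* $f_0^{\ell,m}$ are required to be polynomial in $t$ and to have no other dependence on $z$.

For $s\le1$ the integral in (2.4) runs over the fixed ball $|q'|\le3$, and $h_s$ is smooth up to $s=0$. Hence expansions of the earlier kernels give expansions of $b^{\ell,m}$. In particular, suppose that $\omega(k)=|k|^2+O(|k|^{r+2})$ and that (2.7) holds for all earlier indices. Then $b^{\ell,m}=b_0^{\ell,m}(t,q)+O_*(s^r)$, where $b_0^{\ell,m}$ is determined by the earlier limit kernels.

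**Proposition 2.3.** *The standard scheme has order $1$. Moreover, for every $J\ge1$,*
$$f^{\ell,m}=f_0^{\ell,m}(t,q)+\sum_{1\le i<J}s^if_i^{\ell,m}(t,z,q)+O_*(s^J), \tag{2.8}$$
*with kernels $f_i^{\ell,m}$ that are polynomial in $(t,z)$.*

*Proof.* We prove (2.7) with $r=1$ by induction. We have $D\le1$, and an even polynomial of degree at most $1$ is constant. So Lemma 2.2 with $R=1$ gives
$$f=\mathcal S_Db_0+s^{-D}c(z)+O_*(s), \tag{2.9}$$
with $c=0$ if $D<0$. It remains to show that $c=0$ if $D=1$, and that $c$ is independent of $z$ if $D=0$. There are three indices with $D\ge0$.

*The index $(4-d,4)$.* Here $b=0$ and $f=\lambda/4$.

*The index $(1,2)$.* For $d\le2$ we have $f=0$. For $d=3$, equation (2.5) gives $f=-\frac{3\lambda}2\varrho(s)/s$, where
$$\varrho(s)=(2\pi)^{-3}\int_{[-\pi,\pi]^3}\chi(\omega^\circ/s^2)\,\frac{dk}{\omega^\circ}=O(s).$$
In both cases $f$ is bounded, so $c=0$.

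*The index $(2,2)$.* The earlier kernels do not depend on $z$. Thus $f(s,0)=\frac a2+e_dz+y(s)$ with $y$ independent of $z$, where
$$e_1=0,\qquad e_2=-\frac{3\lambda}{4\pi},\qquad e_3=\frac{3\lambda^2}{16\pi^2}.$$
It suffices to prove $y(s)=e_d\log s+O(1)$. Indeed, let $s\to0$ in (2.9) with $z$ fixed. The polynomial $\mathcal S_0b_0(t,0)-e_dt$ is then bounded, hence constant. So $c(z)$ equals a fixed constant plus $\lim_{s\to0}(y(s)-e_d\log s)$.

For $d=1$ we have $y=0$. For $d=2$ we have $b=\frac{3\lambda}2(2\pi)^{-2}\int h_s=\frac{3\lambda}{4\pi}+O(s^2)$, which gives the claim.

For $d=3$, let $\Gamma_s$ be the function on $\mathbb Z^3$ with Fourier transform $(1-\chi(\omega^\circ/s^2))/\omega^\circ$. Write $F^m(k)=s^{D(2,m)}f^{2,m}(s,k/s)$. Integrating (2.5) for $m=6,4,2$ in turn gives
$$F^6=-\frac{\lambda^2}2\operatorname{Sym}\hat\Gamma_s(k_1+k_2+k_3),\qquad F^4=\lambda^2\operatorname{Sym}\Big(3\varrho(s)\hat\Gamma_s(k_1)-\frac94\widehat{\Gamma_s^2}(k_1+k_2)\Big),$$
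$$y(s)=-3\lambda^2\sum_x\Gamma_s(x)^3+\frac92\lambda^2\varrho(s)\sum_x\Gamma_s(x)^2 .$$
By Plancherel, $\sum_x\Gamma_s^2\lesssim1/s$, so the last term is bounded. Next, $|\Gamma_s-G|\le\varrho(s)\lesssim s$, and $G(x)=(4\pi|x|)^{-1}+O(|x|^{-2})$ by [LL10, Thm. 4.3.1]. Hence
$$\sum_{|x|\le1/s}\Gamma_s^3=\frac{\log(1/s)}{16\pi^2}+O(1),\qquad\sum_{|x|>1/s}|\Gamma_s|^3\lesssim s\sum_x\Gamma_s^2\lesssim1 .$$
This proves the claim for $d=3$, and so the scheme has order $1$.

A second induction, using Lemma 2.2 with $R=J$, gives an expansion of $f$ with remainder $O_*(s^J)$. By (2.7), its terms with nonpositive powers of $s$ reduce to $f_0$. This is (2.8). ∎

**Proposition 2.4.** *For every $r$ there is a scheme of order $r$ with the same limit kernels as the standard scheme.*

*Proof.* Choose an even $\mu\ge r+4$, and let
$$\omega(k)=\sum_{i=1}^d\sum_{j=1}^r\frac{2\,(2\sin(k_i/2))^{2j}}{j^2\binom{2j}j}.$$
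The inner sum truncates a series of nonnegative terms whose sum is $k_i^2$ for $|k_i|\le\pi$. So $\omega$ has all the required properties.

The kernels $w^{\ell,m}$ with $D=4-m$ are now fixed by (1.2). We choose the others inductively. By the previous proof, the standard limit kernel is $f_0=\mathcal S_Db_0+c$, where the constant $c$ vanishes unless $D=0$. If (2.7) holds with the standard limit kernels at all earlier indices, Lemma 2.2 gives
$$f-f_0=s^{-D}\,(T_{r+D}w+\kappa-c)(sq)+O_*(s^r). \tag{2.10}$$
We need the polynomial in (2.10) to vanish. There are three cases.

If $D\le-r$, it vanishes for any $w$, and we add no term to $W$. This case includes the term $n^{4-\mu}\phi^\mu$.

If $-r<D\le3-m$, then $m<\mu$, and we are free to choose $w$ with $T_{r+D}w=c-\kappa$. To construct it, extend $c-\kappa$ to $(\mathbb R^d)^m$ by composing with the orthogonal projection onto $E_m$. Then replace each scalar variable $x$ by one fixed odd trigonometric polynomial of the form $x+O(x^{r+1})$. The result is even and symmetric, and it has the required Taylor polynomial.

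If $-r<D=4-m$, then $(\ell,m+2)\notin I$, so the integral in (2.4) is absent. Since $h_s(\bar q)=0$ for $|\bar q|\le1$, the kernel $b$ vanishes on a fixed ball around $q=0$. On this ball, (2.3) gives $f=\lambda/4$ if $m=4$ and $f=0$ otherwise. The same is true for the standard scheme, so $f-f_0=0$ there. Every monomial in the first term of (2.10) carries a power of $s$ less than $r$, so that term is zero.

Only finitely many indices have $D>-r$. Hence these choices define a polynomial $W$. ∎

From now on we only consider the standard scheme and the schemes of Proposition 2.4.

### 2.4 Bounds on the effective potential

Fix $\gamma=0.99$.

**Lemma 2.5.** *Let $1\le L\le L_*$ and let $\phi,\zeta$ be $L$-band-limited. Suppose that $\|\phi\|_\infty\le B$, where $1\le B\lesssim L^\gamma$. Then, with constants depending on $M$,*
$$\|\nabla V_L(\phi)-\lambda\phi^3\|_\infty\lesssim_*LB+L^{-2}B^5, \tag{2.11}$$
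$$\|\nabla^2V_L(\phi)\zeta\|_\infty\lesssim_*L^{2\gamma}\|\zeta\|_\infty, \tag{2.12}$$
$$|\mathcal E_L(\phi)-\mathcal E_L(0)|\lesssim_*L^{3-M/150}. \tag{2.13}$$

*Proof.* In $\nabla V_L^{\ell,m}(\phi)$ we may multiply the kernel by $\prod_{i<m}\chi(\omega_n(p_i)/2L^2)$. By (2.7) and Lemma 2.1,
$$\|\nabla V_L^{\ell,m}(\phi)\|_\infty\lesssim_*L^DB^{m-1},\qquad\|\nabla^2V_L^{\ell,m}(\phi)\zeta\|_\infty\lesssim_*L^DB^{m-2}\|\zeta\|_\infty .$$
The index $(4-d,4)$ contributes exactly $\lambda\phi^3$ to the gradient. The other indices have $D\le1$ if $m=2$, $D\le-1$ if $m=4$, and $D\le4-m$ in general. This proves (2.11) and (2.12).

Since $m-2\le2\ell/(4-d)$, we have
$$D+\gamma(m-2)\le2-\frac{2(1-\gamma)}{4-d}\,\ell\le2-\frac\ell{150}.$$
Thus $\|\nabla V_L^{\ell,m}(\phi)\|_\infty\lesssim_*L^{3-\ell/150}$. By (2.1), the quadratic terms of (2.6) with $\ell_1+\ell_2>M$ satisfy (2.13).

For the remaining terms we use Poisson's formula
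$$\sum_{p'\in\Pi_n^*}F(p')-\check F(0)=\sum_{y\in\mathbb Z^d\setminus\{0\}}\check F(y).$$
By Lemma 2.1, each difference between a sum and an integral is $\lesssim_*L^{-k}$ for every $k$, together with its derivatives in the other variables. Applying Lemma 2.1 in those variables finishes the proof. ∎

## 3 Main proofs

### 3.1 The law of the low frequencies

Fix $1\le L\le L_*$. Let $X_L$ be the space of real functions on $\Pi_n$ with frequencies in $\{p\in\Pi_n^*:|p|\le3L\}$. Let $(Z_K)_{K\ge L}$ be the continuous Gaussian martingale with $Z_L=0$ and covariance $\int_L^K\dot C_{K'}\,dK'$. Define a $\sigma$-finite measure on pairs $(g,Z)$, with $g\in X_L$, by
$$\mathbb Q=e^{-\frac12\langle g,A_ng\rangle_n}dg\otimes\operatorname{Law}(Z),$$
and put
$$\phi_K=\sigma_Lg+Z_K,\qquad\phi=\phi_{L_*},\qquad\mathbb P\propto e^{-U_n(\phi)}\,\mathbb Q .$$
The field $\phi_K$ is $K$-band-limited. Under $\mathbb Q$ its zero mode has Lebesgue distribution, and its other modes are Gaussian with variances $\chi_K/\omega_n$. Hence $\mathbb P$ can be normalised to a probability measure, under which
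$$\phi\sim\nu_n,\qquad\hat g(p)=\hat\phi(p)\quad\text{whenever }\omega_n(p)\le L^2. \tag{3.1}$$

Under $\mathbb Q$, the fields $g-\sigma_L\phi$ and $(\phi_K-\chi_K\phi)_K$ have no zero mode, and they are Gaussian and uncorrelated with $\phi$. So they are independent of $\phi$, and they keep their Gaussian law under $\mathbb P$. It follows that
$$\|g-\sigma_L\phi\|_\infty+\|\phi_L-\chi_L\phi\|_\infty\prec L^{-\alpha},\qquad\sup_{K\in[L,L_*]}K^{-1/2}\|\phi_K-\chi_K\phi\|_\infty\prec1. \tag{3.2}$$
Indeed, the first two fields have pointwise variance $\lesssim L^{d-2}$. For the supremum we compute under $\mathbb Q$, writing
$$\phi_K-\chi_K\phi=(1-\chi_K)(1-\chi_{L/2})\sigma_Lg+Z_K-\chi_KZ_{2K}.$$
The field $(1-\chi_{L/2})\sigma_Lg$ has variance $\lesssim L^{d-2}$. Each $Z_K(x)$ is a time-changed Brownian motion with variance $\lesssim K$. The claim follows from (2.1) and the reflection principle on dyadic intervals.

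On $X_L$ define the function and the probability measure
$$H_{n,L}(g)=\tfrac12\langle g,A_ng\rangle_n+V_L(\sigma_Lg),\qquad\pi_{n,L}(dg)\propto\mathbf 1_{\|g\|_\infty\le L^\gamma}\,e^{-H_{n,L}(g)}\,dg .$$
The next two lemmas use the following hypothesis on $\phi\sim\nu_n$, for some $\delta\in(0,1)$. It is verified by a bootstrap in Section 3.2.
$$\|\chi_K\phi\|_\infty\prec K^{0.985}\qquad\text{for }K\ge n^\delta. \tag{$\mathrm A_\delta$}$$

**Lemma 3.1.** *Assume $(\mathrm A_\delta)$, let $R>0$, and let $M$ be large enough in terms of $R$ and $\delta$. Then, uniformly in $L\in[n^\delta,L_*]$,*
$$\|g\|_\infty\prec L^{0.985},\qquad\|\operatorname{Law}_{\mathbb P}(g)-\pi_{n,L}\|_{\rm TV}\lesssim n^{-R}.$$

*Proof.* Let $C_0\ge1$ bound the norm of $\sigma_L$ in (2.1). Let $\tau$ be the first $K\in[L,L_*]$ with $\|\phi_K\|_\infty\ge2C_0K^\gamma$, and let $\tau=\infty$ if there is none.

We have $\sigma_L\phi=\sigma_L\chi_{2L}\phi$, and $\|\chi_K\phi\|_\infty\lesssim\|\chi_{K'}\phi\|_\infty$ for the dyadic $K'\in[2K,4K)$. So $(\mathrm A_\delta)$ and (3.2) give the bound on $g$, as well as
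$$\mathbb P(\|g\|_\infty\le L^\gamma,\ \tau=\infty)=1-O(n^{-R}). \tag{3.3}$$

Now fix $g$ with $\|g\|_\infty\le L^\gamma$, and let $\mathbb Q_g$ be the law of $Z$ with this $g$ held fixed. Consider the martingale
$$\mathcal M_K=\int_L^{K\wedge\tau}\langle\nabla V_{K'}(\phi_{K'}),dZ_{K'}\rangle_n .$$
By Itô's formula and (2.6), on $\{\tau=\infty\}$ we have
$$U_n(\phi)=V_L(\sigma_Lg)+\mathcal M_{L_*}+\tfrac12\langle\mathcal M\rangle_{L_*}+\int_L^{L_*}\mathcal E_K(\phi_K)\,dK .$$
By (2.13), for large $M$ the last integral equals $c+O(n^{-R})$, where $c=\int_L^{L_*}\mathcal E_K(0)\,dK$ does not depend on $g$.

The integrand of $\mathcal M$ is bounded, so $\tilde{\mathbb Q}_g=\exp(-\mathcal M_{L_*}-\frac12\langle\mathcal M\rangle_{L_*})\,\mathbb Q_g$ is a probability measure. We obtain
$$\mathbb Q_g\big[e^{-U_n(\phi)}\mathbf 1_{\tau=\infty}\big]=e^{-c-V_L(\sigma_Lg)+O(n^{-R})}\,\tilde{\mathbb Q}_g(\tau=\infty). \tag{3.4}$$

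By Girsanov's theorem, for $K\le\tau\wedge L_*$,
$$\phi_K=\sigma_Lg+\tilde Z_K-\int_L^K\dot C_{K'}\nabla V_{K'}(\phi_{K'})\,dK',$$
where $\tilde Z$ has under $\tilde{\mathbb Q}_g$ the original law of $Z$. The first term has norm at most $C_0K^\gamma$. By (2.1) and (2.11), the last has norm $\lesssim_*K^{3\gamma-2}$, which is $o(K^\gamma)$ since $K\ge n^\delta$.

Thus $\tau<\infty$ forces $\sup_KK^{-\gamma}\|\tilde Z_K\|_\infty\ge1/2$. By the Gaussian bounds used for (3.2), this event has probability $O(n^{-R})$, uniformly in $g$.

By (3.4), the measure $\mathbb P(g\in\cdot\,,\|g\|_\infty\le L^\gamma,\tau=\infty)$ therefore has density $c'(1+O(n^{-R}))$ with respect to $\pi_{n,L}$, for some number $c'$. By (3.3), $c'=1+O(n^{-R})$, and the lemma follows. ∎

Next we show that the coarse-grained field approximately solves an elliptic equation. Put $\bar\beta=\max(0,-\alpha)$.

**Lemma 3.2.** *Assume $(\mathrm A_\delta)$. Let $L\in[n^\delta,L_*]$, and suppose that $\|\chi_L\phi\|_\infty\prec B$ with $L^{\bar\beta}\le B\le L^{0.985}$. Then*
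$$\big\|\chi_{L/2}\big(A_n\phi+\lambda(\chi_L\phi)^3\big)\big\|_\infty\prec L^{2-\alpha}+LB+L^{-2}B^5, \tag{3.5}$$
$$\|(\chi_{L/4}-\chi_{L/8})\phi\|_\infty\prec L^{-\alpha}+L^{-1}B+L^{-2}B^3. \tag{3.6}$$

*Proof.* Fix $R$ and take $M$ from Lemma 3.1. For $x\in\Pi_n$ define $\zeta\in X_L$ by $\langle\zeta,f\rangle_n=\chi_{L/2}f(x)$ for all $f$. Then $\sigma_L\zeta=\zeta$, $\|\zeta\|_\infty\lesssim L^d$ and $\langle|\zeta|,1\rangle_n\lesssim1$. The derivative of $H_{n,L}$ in the direction $\zeta$ is
$$Y(g)=\chi_{L/2}\big(A_ng+\nabla V_L(\sigma_Lg)\big)(x).$$
By (2.12), the second derivative in this direction is $\lesssim L^{d+2}$ on $\{\|g\|_\infty\le L^\gamma\}$.

Let $y=L^{\alpha-2}=L^{-(d+2)/2}$, so that $\|y\zeta\|_\infty\lesssim L^{1/2}$. If $\|g\|_\infty\le L^\gamma/2$, then $\|g\mp y\zeta\|_\infty\le L^\gamma$ and
$$H_{n,L}(g\mp y\zeta)\le H_{n,L}(g)\mp yY(g)+C .$$
Translation invariance of Lebesgue measure gives
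$$\int\mathbf 1_{\|g\|_\infty\le L^\gamma/2}\,e^{\pm yY(g)}\,\pi_{n,L}(dg)\le e^C .$$
With Lemma 3.1, this yields $\mathbb P(|Y(g)|>n^\kappa L^{2-\alpha})\lesssim n^{-R}$ for every $\kappa>0$.

By (3.1), $\chi_{L/2}g=\chi_{L/2}\phi$. By (3.2), the field $\phi_L=\sigma_Lg$ satisfies $\|\phi_L\|_\infty\prec B$. So (2.11) and (3.2) allow us to replace $\nabla V_L(\phi_L)$ by $\lambda(\chi_L\phi)^3$, at a cost $\prec LB+L^{-2}B^5+B^2L^{-\alpha}$.

The left side of (3.5) does not involve $M$, and $R$ was arbitrary. A union bound over $x$ therefore gives (3.5). Applying $A_n^{-1}(\chi_{L/4}-\chi_{L/8})$ and using (2.1) gives (3.6). ∎

### 3.2 A priori bounds on the approximations

The operator $A_n$ need not satisfy a maximum principle. We therefore start the bootstrap with an energy estimate.

**Lemma 3.3.** *For $\phi\sim\nu_n$, $x_0\in\Pi_n$ and $p<\infty$, we have $\|\phi(x_0)\|_{L^p(\nu_n)}\lesssim_pn^{15/16}$. In particular, $\|\phi\|_\infty\prec n^{15/16}$.*

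*Proof.* Let $\rho(x)=\exp(-n^{3/4}\operatorname{dist}(x,x_0))$ and $Y=\langle\rho^2,\phi^4\rangle_n$. Then $\sum_x\rho(x)^2\lesssim n^{d/4}$. If $x$ and $x'$ are a bounded number of grid steps apart, then $|\rho(x)-\rho(x')|\lesssim n^{-1/4}\rho(x)$.

The matrix of $A_n$ is symmetric and positive semidefinite, has finite range, and has entries $O(n^2)$. Hence
$$\begin{aligned}\langle A_n\phi,\rho^2\phi\rangle_n&=\langle A_n(\rho\phi),\rho\phi\rangle_n+\frac{n^{-d}}2\sum_{x,x'}A_n(x,x')(\rho(x)-\rho(x'))^2\phi(x)\phi(x')\\&\ge-Cn^{3/2}\langle\rho^2,\phi^2\rangle_n .\end{aligned}$$

By Young's inequality, a term of degree $m$ in $W$ contributes $\lesssim_*n^{3-m}\langle\rho^2,\phi^m\rangle_n$ to $|\langle\nabla U_n,\rho^2\phi\rangle_n|$. For $4\le m<\mu$ we have
$$n^{3-m}\phi^m\le n^{-1}\big(\phi^4+n^{4-\mu}\phi^\mu\big),$$
so these contributions are absorbed by those of the first two terms of (1.2). Altogether,
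$$\langle\nabla S_n,\rho^2\phi\rangle_n\ge\tfrac34\lambda Y-Cn^{3/2}\langle\rho^2,\phi^2\rangle_n\ge\tfrac12\lambda Y-Cn^{3-3d/4}.$$

For an integer $p\ge0$, the vector field $\phi\mapsto Y^p\rho^2\phi$ has divergence at most $(\sum_x\rho^2+4p)Y^p$. Integration by parts gives
$$\mathbb E\big[Y^p\langle\nabla S_n,\rho^2\phi\rangle_n\big]\lesssim_pn^{d/4}\,\mathbb EY^p .$$
Since $d/4\le3-3d/4$, we get $\mathbb EY^{p+1}\lesssim_pn^{3-3d/4}\,\mathbb EY^p$. The claim follows because $\phi(x_0)^4\le n^dY$ and $3+d/4\le15/4$. ∎

**Theorem 3.4.** *For $\phi\sim\nu_n$ we have $\|\chi_K\phi\|_\infty\prec K^{\bar\beta}$ for $K\ge1$, and $\|\iota\phi\|_{B^\alpha}\prec1$. In particular, $(\mathrm A_\delta)$ holds for every $\delta\in(0,1)$.*

*Proof.* **Step 1.** We show that, for every $\delta>0$,
$$\|\chi_K\phi\|_\infty\prec K^{0.98}\qquad\text{for }K\ge n^\delta. \tag{3.7}$$
For $\delta=0.96$ this follows from Lemma 3.3, since $0.96\cdot0.98>15/16$. It suffices to show that (3.7) for some $\delta\le0.96$ implies (3.7) for $0.996\,\delta$.

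For $K\le n^\delta$ we have $\|\chi_K\phi\|_\infty\lesssim\|\chi_{2n^\delta}\phi\|_\infty\prec n^{0.98\delta}$. Since $0.98<0.985\cdot0.995$, hypothesis $(\mathrm A_{0.995\delta})$ holds. So Lemma 3.2 applies at every scale $L\ge n^{0.995\delta}$, with $B=L^{0.985}$.

Let $L\in[n^{0.996\delta},2n^\delta]$, and put $v=\chi_{L/2}\phi$ and $v'=\chi_{L/32}\phi$. By (3.6) at the scales $L/4,L/2,\dots,4L$, the functions $\chi_L\phi$, $v$ and $v'$ differ by $\prec L^{0.955}$. Their cubes therefore differ by $\prec L^{2.925}$.

The frequencies of $(v')^3$ are at most $9L/32$, so $\chi_{L/2}\big((v')^3\big)=(v')^3$. Hence (3.5) gives $\|A_nv+\lambda v^3\|_\infty\prec L^{2.925}$.

By (2.1), and since $n^{-2}\lesssim L^{-2/0.96}$, we also have $\|(A_n+\Delta_n)v\|_\infty\prec n^{-2}L^{4.985}\lesssim L^{2.925}$. Thus
$$\|-\Delta_nv+\lambda v^3\|_\infty\prec L^{2.925}.$$
At a point where $|v|$ is maximal, $-v\Delta_nv\ge0$. Therefore $\|v\|_\infty\prec L^{0.975}$, which completes the induction step.

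**Step 2.** As above, for $K\le n^\delta$ we have $\|\chi_K\phi\|_\infty\prec n^\delta$. Since $\delta$ is arbitrary, $\|\chi_K\phi\|_\infty\prec K^\beta$ holds for all $K\ge1$ with $\beta=0.98$.

Suppose that this bound holds for some $\beta\in[\bar\beta,0.98]$. Then, for all $K\ge2$,
$$\|(\chi_K-\chi_{K/2})\phi\|_\infty\prec K^{-\alpha}+K^{\beta-1}+K^{3\beta-2}. \tag{3.8}$$
For $n^\delta\le K\le12n$ this is (3.6), and for larger $K$ the left side vanishes. For $K\le n^\delta$ it holds up to a factor $n^{2\delta}$, and again $\delta$ is arbitrary.

Summing (3.8) over dyadic scales, we may replace $\beta$ by $\max(\bar\beta,3\beta-2)$. After finitely many repetitions we reach $\beta=\bar\beta$. The right side of (3.8) is then $\lesssim K^{-\alpha}$. The frequencies of $(\chi_K-\chi_{K/2})\phi$ lie in $\{K/2\le|p|\le3K\}$, so (1.3) gives the Besov bound. ∎

### 3.3 Proof of Theorem 1.3

We may assume $\delta\le1/2$. Let $n^\delta\le L\le n^{1-\delta}$. Through $\iota$ we identify $X_L$ with the space of real trigonometric polynomials with frequencies $|p|\le3L$, which does not depend on $n$. Let
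$$\mathcal G_L=\{g\in X_L:\|g\|_{L^\infty(\mathbb T^d)}\le L^\gamma\}.$$
By Theorem 3.4, Lemma 3.1 applies. Together with (1.3) it gives $\mathbb P(g\notin\mathcal G_L)\lesssim n^{-R}$. So Lemma 3.1 remains true if $\pi_{n,L}$ is conditioned on $\mathcal G_L$, which we do from now on.

Since $L/n\to0$, there is no aliasing in $H_{n,L}$. With $s=L/n$, it is a finite sum of terms
$$L^D\sum_{p\in E_m\cap(2\pi\mathbb Z^d)^m}F(s,p/L)\,\hat g(p_1)\cdots\hat g(p_m). \tag{3.9}$$
In one of them, $D=m=2$ and $F=\omega(sq_1)/2s^2$. In the others, $F=f^{\ell,m}(s,q)\prod_i\sigma(\omega(sq_i)/s^2)$.

By Lemma 2.1, on $\mathcal G_L$ an expression of the form (3.9) is bounded by $L^{D+\gamma m}$ times a local $C^k$ norm of $F$. Since $D\le4-m$, we have $D+\gamma m\le3.98$, whatever the value of $M$. For a scheme of order $r$, (2.7) therefore gives
$$\sup_{\mathcal G_L}|H_{n,L}-H_L|\lesssim(L/n)^rL^4. \tag{3.10}$$
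Here $H_L$ is built from the limit kernels. It depends on $M$, but neither on $n$ nor on the scheme.

Let $\nu_{n,L}=(P_L\iota)_\#\nu_n$. By (3.1), this is the law of $P_Lg$. Consider two schemes of order at least $r$, with measures $\nu_n$ and $\nu_n'$, and use the same $M$ for both. Lemma 3.1 and (3.10) give, for every $R$,
$$\|\nu_{n,L}-\nu'_{n',L}\|_{\rm TV}\lesssim(L/n)^rL^4+n^{-R},\qquad n\le n'\le2n,\quad n^\delta\le L\le n^{1-\delta}. \tag{3.11}$$
The left side can only decrease when $L$ decreases.

First take $r=1$ and $L=n^{1/10}$, so that the right side is $O(n^{-1/2})$. Summing over doublings of $n$ shows that, for each fixed $L$, the sequence $\nu_{n,L}$ converges in total variation. The limit is the same for all our schemes. These limits are consistent in $L$, and they define the law $\nu$ of a random Fourier series. We show below that this series is almost surely a distribution.

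Next take a scheme of order $r\ge(R+4)/\delta$. Apply (3.11) to the pairs $(2^kn,2^{k+1}n)$ with $L=(2^kn)^{1-\delta}$, and sum over $k\ge0$. This proves (i).

For (ii), take a scheme from (i) with $R=2$ and with $\delta$ so small that $\theta<\alpha-3\delta$. Sample $\phi\sim\nu$. Conditionally on $\phi$, sample each $\phi^n$ by coupling its low frequencies maximally to those of $\phi$, and drawing the others from their conditional law under $\nu_n$. By (i), Theorem 3.4 and the Borel–Cantelli lemma, almost surely for all large $n$,
$$P_{n^{1-\delta}}\iota\phi^n=P_{n^{1-\delta}}\phi,\qquad\|\iota\phi^n\|_{B^\alpha}\le n^\delta .$$
For large $j$ and $n=8^j$ we get $\phi^{[j]}=(\iota\phi^n)^{[j]}$. Hence $\phi\in B^{\alpha-3\delta}$ almost surely.

Since $\phi-\iota\phi^n$ has only frequencies above $n^{1-\delta}$,
$$\|\phi-\iota\phi^n\|_{B^\theta}\lesssim n^{(1-\delta)(\theta-\alpha+3\delta)}\big(\|\phi\|_{B^{\alpha-3\delta}}+n^\delta\big).$$
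Choosing $\delta$ small in terms of $\theta$ and $\varepsilon$ proves (ii). ∎

### 3.4 Proof of Theorem 1.4

Let $a_n=\int\Phi(\langle\phi,\psi\rangle_n)\,d\nu_n$ and fix $R$. We first expand $a_n$ on dyadic ranges of $n$, and then glue these expansions together.

**Step 1: local expansions.** Let $N$ be a large power of $2$, let $L=N^{1/10}$, and let $N\le n\le4N$. Put $\Psi(g)=\Phi(\langle g,P_L\psi\rangle)$. By (3.1), for every $j$,
$$\langle\phi,\psi\rangle_n=\langle g,P_L\psi\rangle+O(L^{-j}\|\phi\|_\infty), \tag{3.12}$$
and the error vanishes in case (b).

By Lemma 3.3, every $L^p$ norm of $\|\phi\|_\infty$ is $O(n)$. So $a_n=\mathbb E\Psi(g)+O(N^{-R})$. Moreover, $\|\Psi(g)\|_{L^2(\mathbb P)}$ and $\sup_{\mathcal G_L}|\Psi|$ are $O(N^{C_1})$, with $C_1$ depending only on $\Phi$.

Choose $M$ so that the total variation error in Lemma 3.1 is $O(N^{-2R-2C_1})$. By the Cauchy–Schwarz inequality,
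$$a_n=\frac{\pi_L\big[\Psi\,e^{-(H_{n,L}-H_L)}\big]}{\pi_L\big[e^{-(H_{n,L}-H_L)}\big]}+O(N^{-R}), \tag{3.13}$$
where the probability measure $\pi_L\propto\mathbf 1_{\mathcal G_L}e^{-H_L}dg$ does not depend on $n$.

Fix an integer $J>2(R+C_1)$. In (3.9), insert (2.8) and the Taylor expansions in $s$ of the other factors. Uniformly on $\mathcal G_L$ we obtain
$$H_{n,L}(g)-H_L(g)=\sum_{1\le i<J}n^{-i}H^{(i)}_L(g,\log n)+O(N^{-J/2}).$$
Each $H_L^{(i)}$ is a polynomial in $\log n$ whose degree is bounded independently of $N$. Its coefficients are $\lesssim L^{i+4}\le N^{i/2}$.

The $i$-th term of the sum is thus $\lesssim_*N^{-i/2}$, and we can expand the exponentials and the quotient in (3.13). By the choice of $J$, the result is
$$a_n=Y_N(n)+O(N^{-R})\qquad\text{for }N\le n\le4N. \tag{3.14}$$
Here $Y_N$ belongs to the space
$$\mathcal Y=\operatorname{span}\big(\{1\}\cup\{x^{-i}(\log x)^j:1\le i<J,\ 0\le j\le J'\}\big),$$
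with $J'$ independent of $N$.

**Step 2: gluing.** The space $\mathcal Y$ is finite-dimensional, invariant under dilations, and consists of analytic functions. Hence the maximum of the absolute value over $N^{-1}\mathbb Z\cap[2,4]$ is a norm on $\mathcal Y$ for large dyadic $N$. These norms increase with $N$.

By (3.14), the function $x\mapsto(Y_N-Y_{2N})(Nx)$ has norm $O(N^{-R})$, so its coefficients are $O(N^{-R})$. Undoing the dilation, the coefficient of $x^{-i}(\log x)^j$ in $Y_N-Y_{2N}$ is $O(N^{i-R+\varepsilon})$ for every $\varepsilon\in(0,1)$.

We sum these bounds over dyadic $N$. For $i<R$, the corresponding coefficient of $Y_N$ converges, with error $O(N^{i-R+\varepsilon})$. For $i\ge R$, it is $O(N^{i-R+\varepsilon})$. Inserting this in (3.14) gives
$$a_n=Q_0+\sum_{1\le i<R}n^{-i}Q_i(\log n)+O(n^{-R+2\varepsilon}),$$
with a constant $Q_0$ and polynomials $Q_i$. By uniqueness of asymptotic expansions, these do not depend on $R$.

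It remains to identify $Q_0$. Applying the above to $\Phi(x)=|x|^{2p}$ shows that all moments of $\langle\phi,\psi\rangle_n$ are bounded in $n$. By (3.11) and (3.12), this vector converges in law to $\langle\phi,\psi\rangle$ under $\nu$, and in case (b) it converges in total variation. Hence $Q_0=\int\Phi(\langle\phi,\psi\rangle)\,d\nu$. ∎
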